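\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{parskip}
\usepackage{hyperref}

\renewcommand{\arraystretch}{1.3}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}[1]{\mathsf{SU}_{#1}}
\newcommand{\Un}[1]{\mathsf{U}_{#1}}
\newcommand{\Sp}[1]{\mathsf{Sp}_{#1}}
\newcommand{\SO}[1]{\mathsf{SO}_{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Isospectral simply connected seven-manifolds]{The Laplace spectrum does not determine the topology of a simply connected manifold in dimensions seven and higher}
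\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exceptional Aloff--Wallach space is shown to be isospectral, for suitable normal homogeneous metrics, to a simply connected circle bundle over $S^2\times S^2\times S^2$. Isospectral closed simply connected manifolds with different second Betti numbers are obtained in every dimension $n\geq 7$.
\end{abstract}

\maketitle

\section{Introduction}

Two closed Riemannian manifolds are called isospectral if their Laplace operators on functions have the same eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$, counted with multiplicity. Equivalently, they have the same heat trace
$$
Z(x)=\sum_{j\geq 0}x^{\lambda_j},\qquad x=e^{-t}\in(0,1).
$$
A basic problem of spectral geometry is to decide how much of the topology of a manifold can be read off from this function.

The spectrum of a surface determines its Euler characteristic. In higher dimensions, Vign\'eras \cite{Vi80} and Ikeda \cite{Ik80} found isospectral manifolds which are not homeomorphic; see \cite{CL26} for recent examples among spherical space forms. In these pairs, as in those given by Sunada's method \cite{Su85}, the two manifolds have a common Riemannian cover, so nothing follows for simply connected manifolds. The first isospectral, non-isometric metrics on closed simply connected manifolds are due to Schueth \cite{Sc99}, who later reached dimension four \cite{Sc01}. There both metrics live on the same manifold.

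This article concerns the following question: \emph{in which dimensions does the spectrum determine the homeomorphism type of a closed simply connected manifold?} In dimensions two and three there is only one such type. Using Sutton's extension of Sunada's method to connected groups \cite{St02}, An, Yu and Yu \cite{AYY13} proved that the spaces
\begin{equation}\label{EQ:AYY}
\SU{4m+2}/\Un{2m+1}\qquad\text{and}\qquad \SU{4m+2}/(\Sp{m}\times\SO{2m+2}),\qquad m\geq 1,
\end{equation}
are isospectral and simply connected, and that their second homotopy groups differ. The first of these pairs has dimension $26$, which to our knowledge is the lowest in the literature. We bring the dimension down to seven.

\begin{theo}\label{THM:seven}
The Aloff--Wallach space $W^7=\SU{3}/\{\diag(z,\bar z,1)\}$ and the circle bundle $Q^7$ over $S^2\times S^2\times S^2$ with Euler class $(1,1,1)$ carry isospectral normal homogeneous metrics. Both manifolds are simply connected, while $b_2(W^7)=1$ and $b_2(Q^7)=2$.
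\end{theo}

In particular, the two manifolds do not even have the same rational homotopy type. Being normal homogeneous, both metrics have non-negative sectional curvature.

The identity behind Theorem~\ref{THM:seven} also yields examples in dimension eight, which cannot be reached by taking products. This answers the question above in all dimensions from seven on.

\begin{theo}\label{THM:all}
For every $n\geq 7$ there are isospectral, closed, simply connected, normal homogeneous $n$-manifolds with different second Betti numbers. For every $n\geq 8$ there are infinitely many such pairs up to scaling.
\end{theo}

Our results do not settle dimensions four, five and six, and we do not know whether seven is the smallest possible dimension.

The proofs run as follows. We write $W^7=G/T$ and $Q^7=G'/T'$, where $G=\Un{3}$ and $G'=\Sp{1}\times\SO{4}$, and where $T$ and $T'$ are two-dimensional tori. The heat trace of a normal homogeneous space is the average of the heat kernel of the group over the isotropy subgroup. By the Weyl formulas, the heat kernel of $\Un{3}$ is a $3\times 3$ determinant of theta series divided by the Weyl denominator. At elements with two mutually inverse eigenvalues this determinant splits into two factors, and these turn out to give the heat kernels of $\Sp{1}$ and of $\SO{4}$. Hence the heat kernels of $G$ and $G'$ agree \emph{pointwise} along $T\cong T'$. Averaging over the whole torus proves Theorem~\ref{THM:seven}, and averaging over circles of varying slope gives the eight-dimensional examples.

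Let us say how this relates to earlier work. The groups $G$ and $G'$ are the isotropy groups in \eqref{EQ:AYY} for $m=1$. The idea of comparing them by splitting a determinant into an even and an odd part comes from \cite{AYY13}. In that paper one compares the Haar measures of the two groups inside $\SU{6}$. Here they act transitively and we compare their heat kernels, so no ambient group is needed; this accounts for the drop in dimension. Factorizations of the same kind for individual characters of $\mathsf{GL}_n$, evaluated at variables and their inverses, were found by Ciucu and Krattenthaler \cite{CK09} and by Ayyer and Behrend \cite{AB19}. Comparing two torus bundles one weight at a time, which is what the pointwise identity amounts to, goes back to Gordon \cite{Go94}.

Section~\ref{S:prelim} recalls the spectrum of a normal homogeneous space and describes the two seven-manifolds. In Section~\ref{S:kernels} we compute the heat kernels, prove Theorem~\ref{THM:seven} and list the first eigenvalues. Theorem~\ref{THM:all} is proved in Section~\ref{S:higher}.

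\section{The homogeneous spaces}\label{S:prelim}

We begin with the general formula for the heat trace, and then fix the groups, tori and metrics used in the rest of the article.

\subsection{The spectrum of a normal homogeneous space}

Let $L$ be a compact connected Lie group with a bi-invariant metric, and let $H$ be a closed subgroup. The normal homogeneous metric on $L/H$ is the one for which $L\to L/H$ is a Riemannian submersion. The fibers are totally geodesic, so the Laplacian of $L/H$ is the restriction of the Laplacian of $L$ to right $H$-invariant functions.

We use the following standard facts; see for instance \cite{Wa73}. Let $\pi$ be an irreducible complex representation of $L$, with highest weight $\lambda$, dimension $d_\pi$ and character $\chi_\pi$. The Laplacian of $L$ acts on the matrix coefficients of $\pi$ by the scalar
$$
c_\pi=|\lambda+\rho|^2-|\rho|^2,
$$
where $\rho$ is half the sum of the positive roots. By the Peter--Weyl theorem, the spectrum of $L/H$ consists of the numbers $c_\pi$, each $\pi$ contributing the multiplicity $d_\pi\dim\pi^H$. Here $\pi^H$ denotes the space of $H$-fixed vectors.

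Throughout we fix $x\in(0,1)$ and put
\begin{equation}\label{EQ:kernel}
K_L(g)=\sum_\pi d_\pi\,\chi_\pi(g)\,x^{c_\pi},\qquad g\in L.
\end{equation}
Up to the factor $\vol(L)$, this is the heat kernel of $L$ based at the identity. Since $|\chi_\pi|\leq d_\pi$ and $d_\pi$ is a polynomial in $\lambda$, the series converges absolutely and uniformly. In particular $K_L$ is continuous.

\begin{lemma}\label{LEM:trace}
The heat trace of $L/H$ is $Z_{L/H}(x)=\int_H K_L(h)\,dh$, where $dh$ is the Haar probability measure of $H$.
\end{lemma}

\begin{proof}
Integrate \eqref{EQ:kernel} term by term, and use $\int_H\chi_\pi(h)\,dh=\dim\pi^H$.
\end{proof}

\subsection{The Aloff--Wallach space}\label{SS:AW}

Let $G=\Un{3}$, with the bi-invariant metric $\langle X,Y\rangle=-\tr(XY)$. The angles $\theta_1,\theta_2,\theta_3$ are then orthonormal coordinates on the maximal torus $\{\diag(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3})\}$. Write $\mathsf{T}^2=(\R/2\pi\Z)^2$, and let $T$ be the image of the injective homomorphism
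$$
\iota\colon \mathsf{T}^2\to G,\qquad \iota(\theta,\varphi)=\diag(e^{i\theta},e^{-i\theta},e^{i\varphi}).
$$

\begin{lemma}\label{LEM:W}
The space $G/T$ is diffeomorphic to $W^7$. It is simply connected and has $b_2=1$.
\end{lemma}

\begin{proof}
We have $\det\iota(\theta,\varphi)=e^{i\varphi}$. Hence $G=\SU{3}\cdot T$, and $\SU{3}$ acts transitively on $G/T$ with isotropy group $\SU{3}\cap T=\{\diag(z,\bar z,1)\}$. Since $\pi_1(\SU{3})=\pi_2(\SU{3})=0$, the homotopy sequence gives $\pi_1(W^7)=0$ and $\pi_2(W^7)=\Z$. The Hurewicz theorem yields $b_2=1$.
\end{proof}

Among the spaces of Aloff and Wallach \cite{AW75}, this is the exceptional one, usually denoted by $W^7_{1,0}$ or $W^7_{1,-1}$.

\subsection{The circle bundle}\label{SS:Q}

Let $G'=\Sp{1}\times\SO{4}$. We give $\Sp{1}$ the metric of the unit sphere in $\mathbb{H}$, and $\SO{4}$ the metric $\langle X,Y\rangle=-\frac12\tr(XY)$. Identify $\R^4=\mathbb{H}=\C\oplus\C j$, and let $R(\beta,\gamma)\in\SO{4}$ multiply the first summand by $e^{i\beta}$ and the second by $e^{i\gamma}$. The angles $\alpha,\beta,\gamma$ are orthonormal coordinates on the maximal torus $\{(e^{i\alpha},R(\beta,\gamma))\}$ of $G'$. Let $T'$ be the image of the injective homomorphism
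$$
\iota'\colon\mathsf{T}^2\to G',\qquad \iota'(\theta,\varphi)=(e^{i\theta},R(\theta,\varphi)).
$$
We shall use the double cover $\Sp{1}\times\Sp{1}\to\SO{4}$ which sends $(g_1,g_2)$ to the map $w\mapsto g_1wg_2^{-1}$. On the maximal torus it is given by
\begin{equation}\label{EQ:cover}
(e^{iu},e^{-iv})\mapsto R(u+v,u-v).
\end{equation}

\begin{lemma}\label{LEM:Q}
The space $G'/T'$ is diffeomorphic to $Q^7$. It is simply connected and has $b_2=2$.
\end{lemma}

\begin{proof}
By \eqref{EQ:cover}, the preimage of $T'$ in $\Sp{1}\times\Sp{1}\times\Sp{1}$ is
$$
\widetilde T=\{(z_1,z_2,z_3)\in(\mathsf{S}^1)^3\mid z_1z_2^{-1}z_3=1\}.
$$
This is a connected two-dimensional torus, and $G'/T'=(\Sp{1})^3/\widetilde T$. The homotopy sequence gives $\pi_1=0$ and $\pi_2=\Z^2$, so $b_2=2$. Moreover, $(\Sp{1})^3/\widetilde T$ is the circle bundle over $(\Sp{1}/\mathsf{S}^1)^3$ associated with the character $z_1z_2^{-1}z_3$. Its Euler class is $(1,1,1)$ when the three spheres are suitably oriented.
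\end{proof}

Both main theorems follow from the next result, which is proved in Section~\ref{S:kernels}.

\begin{theorem}\label{THM:kernels}
For all $x\in(0,1)$ and all $(\theta,\varphi)\in\mathsf{T}^2$ we have
$$
K_G(\iota(\theta,\varphi))=K_{G'}(\iota'(\theta,\varphi)).
$$
Consequently, for every closed subgroup $S\subset\mathsf{T}^2$ the normal homogeneous spaces $G/\iota(S)$ and $G'/\iota'(S)$ are isospectral.
\end{theorem}

\section{Heat kernels and the seven-dimensional pair}\label{S:kernels}

In the first two subsections we express the two sides of Theorem~\ref{THM:kernels} through the series
$$
A(\theta)=\sum_{l\in\Z}x^{l^2}\cos l\theta,\qquad
B(\theta)=\sum_{l\in\Z}l\,x^{l^2}\sin l\theta,\qquad
C(\theta)=\sum_{l\in\Z}l^2x^{l^2}\cos l\theta,
$$
and the combination
$$
E(\theta,\varphi)=C(\theta)A(\varphi)-A(\theta)C(\varphi).
$$
Note that $A$ and $C$ are even, while $B$ is odd. The third subsection contains the proofs of Theorems~\ref{THM:kernels} and~\ref{THM:seven}, and the fourth a direct check of the first eigenvalues.

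\subsection{The unitary group}

\begin{proposition}\label{PROP:unitary}
If $\sin\theta\neq0$ and $\cos\theta\neq\cos\varphi$, then
$$
K_G(\iota(\theta,\varphi))=\frac{B(\theta)\,E(\theta,\varphi)}{4x^2\sin\theta\,(\cos\theta-\cos\varphi)}.
$$
\end{proposition}

\begin{proof}
Here $\rho=(1,0,-1)$, and the irreducible representations are indexed by the integer triples $l=\lambda+\rho$ with $l_1>l_2>l_3$. We have $c_l=l_1^2+l_2^2+l_3^2-2$. At a regular element $g=\diag(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3})$, the Weyl dimension and character formulas read
$$
d_l=\tfrac12\prod_{j<k}(l_j-l_k)=\tfrac12\det\big(l_m^{\,3-j}\big)_{j,m},\qquad
\chi_l(g)=\frac{1}{D}\det\big(e^{il_m\theta_k}\big)_{m,k},
$$
where $D=\prod_{j<k}2i\sin\frac{\theta_j-\theta_k}{2}$. All series below converge absolutely, so the Cauchy--Binet formula gives
\begin{align*}
2x^2D\,K_G(g)
&=\sum_{l_1>l_2>l_3}\det\big(l_m^{\,3-j}\big)_{j,m}\,\det\big(x^{l_m^2}e^{il_m\theta_k}\big)_{m,k}\\
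&=\det\Big(\sum_{l\in\Z}l^{3-j}x^{l^2}e^{il\theta_k}\Big)_{j,k}.
\end{align*}
The $k$-th column of the last matrix has entries $C(\theta_k)$, $iB(\theta_k)$, $A(\theta_k)$.

Now put $(\theta_1,\theta_2,\theta_3)=(\theta,-\theta,\varphi)$. Subtracting the second column from the first, we get
$$
\det\begin{pmatrix}
C(\theta)&C(\theta)&C(\varphi)\\
iB(\theta)&-iB(\theta)&iB(\varphi)\\
A(\theta)&A(\theta)&A(\varphi)
\end{pmatrix}
=\det\begin{pmatrix}
0&C(\theta)&C(\varphi)\\
2iB(\theta)&-iB(\theta)&iB(\varphi)\\
0&A(\theta)&A(\varphi)
\end{pmatrix},
$$
which equals $-2iB(\theta)E(\theta,\varphi)$. The denominator is
$$
D=(2i)^3\sin\theta\,\sin\frac{\theta-\varphi}{2}\,\sin\frac{-\theta-\varphi}{2}
=-4i\sin\theta\,(\cos\theta-\cos\varphi).
$$
It is nonzero by assumption, and dividing by $2x^2D$ finishes the proof.
\end{proof}

\subsection{The product group}

\begin{proposition}\label{PROP:product}
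If $\sin\alpha\neq0$ and $\cos\beta\neq\cos\gamma$, then
$$
K_{G'}(e^{i\alpha},R(\beta,\gamma))=\frac{B(\alpha)}{2x\sin\alpha}\cdot\frac{E(\beta,\gamma)}{2x(\cos\beta-\cos\gamma)}.
$$
\end{proposition}

\begin{proof}
The kernel of a Riemannian product of groups is the product of the kernels, so we treat the two factors separately.

For each $a\geq1$, the group $\Sp{1}$ has one irreducible representation $V_a$ of dimension $a$. Its eigenvalue is $a^2-1$, and its character at $e^{i\alpha}$ is $\sin a\alpha/\sin\alpha$. Thus
$$
K_{\Sp{1}}(e^{i\alpha})=\sum_{a\geq1}a\,\frac{\sin a\alpha}{\sin\alpha}\,x^{a^2-1}=\frac{B(\alpha)}{2x\sin\alpha}.
$$

For $\SO{4}$ we have $\rho=(1,0)$. The irreducible representations are indexed by the integer pairs $(p,q)=\lambda+\rho$ with $p>|q|$, and they lift to the representations $V_{p+q}\otimes V_{p-q}$ of the double cover. Hence $d_{p,q}=p^2-q^2$ and $c_{p,q}=p^2+q^2-1$. By \eqref{EQ:cover}, with $u=\frac{\beta+\gamma}{2}$ and $v=\frac{\beta-\gamma}{2}$, the character is
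$$
\chi_{p,q}(R(\beta,\gamma))=\frac{\sin((p+q)u)\,\sin((p-q)v)}{\sin u\,\sin v}
=\frac{\cos(p\beta+q\gamma)-\cos(q\beta+p\gamma)}{\cos\beta-\cos\gamma}.
$$
Therefore
$$
x(\cos\beta-\cos\gamma)\,K_{\SO{4}}(R(\beta,\gamma))=\sum_{p>|q|}F(p,q),
$$
where
$$
F(p,q)=(p^2-q^2)\big(\cos(p\beta+q\gamma)-\cos(q\beta+p\gamma)\big)\,x^{p^2+q^2}.
$$
The function $F$ vanishes when $|p|=|q|$. It is invariant under the maps $(p,q)\mapsto(q,p)$ and $(p,q)\mapsto(-p,-q)$, which together permute the four components of $\{|p|\neq|q|\}$ transitively. Consequently
$$
\sum_{p>|q|}F(p,q)=\frac14\sum_{(p,q)\in\Z^2}F(p,q)
=\frac12\sum_{(p,q)\in\Z^2}(p^2-q^2)\cos(p\beta+q\gamma)\,x^{p^2+q^2}.
$$
Expand $\cos(p\beta+q\gamma)=\cos p\beta\cos q\gamma-\sin p\beta\sin q\gamma$. The second term is odd in $p$ and contributes nothing, while the first contributes $\frac12E(\beta,\gamma)$. This gives the second factor in the statement.
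\end{proof}

\subsection{Isospectrality}

\begin{proof}[Proof of Theorem~\ref{THM:kernels}]
Put $\alpha=\beta=\theta$ and $\gamma=\varphi$ in Proposition~\ref{PROP:product}, and compare with Proposition~\ref{PROP:unitary}. The continuous functions $K_G\circ\iota$ and $K_{G'}\circ\iota'$ agree on the dense subset of $\mathsf{T}^2$ where $\sin\theta\neq0$ and $\cos\theta\neq\cos\varphi$. Hence they agree everywhere.

Let $S\subset\mathsf{T}^2$ be a closed subgroup. The maps $\iota$ and $\iota'$ carry the Haar probability measure of $S$ to those of $\iota(S)$ and $\iota'(S)$. By Lemma~\ref{LEM:trace},
$$
Z_{G/\iota(S)}(x)=\int_SK_G(\iota(s))\,ds=\int_SK_{G'}(\iota'(s))\,ds=Z_{G'/\iota'(S)}(x)
$$
for all $x\in(0,1)$. Thus the two spaces are isospectral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:seven}]
Theorem~\ref{THM:kernels} with $S=\mathsf{T}^2$ shows that $G/T$ and $G'/T'$ are isospectral. The remaining assertions are Lemmas~\ref{LEM:W} and~\ref{LEM:Q}.
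\end{proof}

\subsection{The first eigenvalues}

The bottom of the two spectra can be checked without the computations above. A weight of $G$ is trivial on $T$ exactly when it has the form $(\mu,\mu,0)$. A weight of $G'$ is trivial on $T'$ exactly when it has the form $(\mu;-\mu,0)$. Table~\ref{TA:eigenvalues} lists all irreducible representations with $c_\pi\leq8$ which contain such a weight. Each contribution to the multiplicity is written as $d_\pi\cdot\dim\pi^T$ or $d_\pi\cdot\dim\pi^{T'}$. The last row shows that the eigenspaces need not match representation by representation.

\begin{table}[ht]
$$
\begin{array}{c|c|c|c|c}
\text{eigenvalue}& (l_1,l_2,l_3)&\text{multiplicity on }W^7&(a;p,q)&\text{multiplicity on }Q^7\\
\hline
0&(1,0,-1)&1\cdot1&(1;1,0)&1\cdot1\\
4&(2,1,-1),\ (1,-1,-2)&3\cdot1+3\cdot1&(1;2,1),\ (1;2,-1)&3\cdot1+3\cdot1\\
6&(2,0,-2)&8\cdot2&(2;2,0)&8\cdot2\\
8&(3,0,-1),\ (1,0,-3)&6\cdot1+6\cdot1&(3;1,0),\ (1;3,0)&3\cdot1+9\cdot1
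\end{array}
$$
\caption{The eigenvalues up to $8$.}\label{TA:eigenvalues}
\end{table}

\section{Higher dimensions}\label{S:higher}

For a positive even integer $k$, consider the circle $S_k=\{(ks,s)\mid s\in\R/2\pi\Z\}\subset\mathsf{T}^2$. The eight-dimensional normal homogeneous spaces
$$
M_k=G/\iota(S_k),\qquad M_k'=G'/\iota'(S_k)
$$
are isospectral by Theorem~\ref{THM:kernels}.

\begin{proposition}\label{PROP:eight}
The spaces $M_k$ and $M'_k$ are simply connected, with $b_2(M_k)=0$ and $b_2(M'_k)=1$. The spaces $M_k$ represent infinitely many homothety classes.
\end{proposition}

\begin{proof}
The determinant maps $\iota(S_k)$ isomorphically onto $\mathsf{S}^1$. Hence $\SU{3}$ acts simply transitively on $M_k$, and $\pi_1(M_k)=\pi_2(M_k)=0$.

We have $\pi_2(G')=0$ and $\pi_1(G')=\pi_1(\SO{4})=\Z_2$. The homotopy sequence of $G'\to M_k'$ therefore ends in
$$
0\to\pi_2(M'_k)\to\Z\to\Z_2\to\pi_1(M_k')\to0 .
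$$
The middle arrow sends the generator to the class of the loop $s\mapsto R(ks,s)$, which is $k+1$ modulo $2$. Since $k$ is even, this arrow is onto. Thus $\pi_1(M_k')=0$ and $\pi_2(M'_k)\cong\Z$. The Betti numbers follow from the Hurewicz theorem.

The fibers of $G\to M_k$ have length $2\pi\sqrt{2k^2+1}$, so $\vol(M_k)\to0$ as $k\to\infty$. Every eigenfunction of $G/T$ pulls back to an eigenfunction of $M_k$ with the same eigenvalue, and hence $0<\lambda_1(M_k)\leq\lambda_1(G/T)$. The scale-invariant quantity $\lambda_1(M_k)^4\vol(M_k)$ is thus positive and tends to zero, so it takes infinitely many values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:all}]
The cases $n=7$ and $n=8$ are Theorem~\ref{THM:seven} and Proposition~\ref{PROP:eight}. For $n\geq9$, let $S^{n-7}(r)$ be the round sphere of radius $r$, and consider
$$
W^7\times S^{n-7}(r)\qquad\text{and}\qquad Q^7\times S^{n-7}(r).
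$$
These spaces are simply connected and normal homogeneous. They are isospectral because heat traces are multiplicative, and their second Betti numbers differ by one by the K\"unneth formula. For small $r$ their first positive eigenvalue equals $\lambda_1(W^7)$, while their volume is proportional to $r^{n-7}$. Different small radii therefore give non-homothetic pairs.
\end{proof}

\begin{remark}
A quotient of $G$ by a subgroup of $T$ has dimension at least seven. Theorem~\ref{THM:kernels} therefore gives no examples in dimensions four, five and six.
\end{remark}

\end{document}
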